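# Hard spheres in the Gross–Pitaevskii limit: condensate and pair excitations, uniformly in time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ bosons in $\mathbb R^3$ with pair interaction $N^2V(N\,\cdot)$, where $V$ is any repulsive radial potential of finite range, hard spheres included. We derive the time-dependent Gross–Pitaevskii equation, uniformly in $t\in\mathbb R$, for all condensed initial states of energy $O(N)$. We then prove that the pair-excitation approximation of Grillakis and Machedon holds in norm at this critical scaling. For uncorrelated initial data the error is a negative power of $N$, again uniformly in time. No smallness is assumed.

## 1. Introduction and results

### 1.1 Setting

Throughout, $V:\mathbb R^3\to[0,\infty]$ is measurable, radial and compactly supported, with scattering length $\mathfrak a>0$. It need not be integrable. Hard spheres correspond to $V=\infty$ on $\{|x|\le\mathfrak a\}$ and $V=0$ elsewhere. Put $V_N=N^2V(N\,\cdot)$ and
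$$H=-\sum_j\Delta_j+\sum_{i<j}V_N(x_i-x_j).$$

On $n$ bosons, $H$ is defined by its closed quadratic form $\mathfrak q$, with domain $\{\psi\in H^1:\mathfrak q(\psi)<\infty\}$. It is self-adjoint on the closure of this domain. We extend $e^{-itH}$, $e^{-sH}$ and the spectral projections by zero on the orthogonal complement. For hard spheres this deletes the overlapping configurations. We also write $H$ for the direct sum over $n$ on the bosonic Fock space $\mathcal F$, where $N$ is a parameter and $\mathcal N$ is the number operator.

The Gross–Pitaevskii equation is
$$i\partial_t\varphi_t=-\Delta\varphi_t+8\pi\mathfrak a|\varphi_t|^2\varphi_t.\tag{1.1}$$

### 1.2 Previous results

*Reduced densities.* The static Gross–Pitaevskii theory covers hard cores [LS, LSSY]. Erdős, Schlein and Yau [ESY1, ESY2] derived (1.1) at fixed times. Rates were obtained in [P, BdOS], and optimal rates in [BS, BK], with constants that grow in time. All these derivations require an integrable potential. To my knowledge, (1.1) has not been derived for hard spheres on any time interval. Uniform-in-time convergence was proved in [DL] for weak interactions and less singular scalings.

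*Norm approximation.* Consider the interactions $N^{3\beta-1}V(N^\beta\cdot)$, so that our case is $\beta=1$. For coherent initial data and $\beta<1/3$, Grillakis and Machedon [GM1] proved a norm approximation by pair excitations with error $N^{-(1-3\beta)/2}(1+t)\log^4(1+t)$. It controls the $N$-particle sector when $\beta<1/6$. The range was extended to $\beta<1/2$ in [K], to $\beta<2/3$ in [GM2], and to $\beta<1$ in [BCS, BNNS]. Global estimates for the effective equations with $\beta<1$ are in [CDGMZ].

For $\beta=1$ the best result is due to Caraci, Oldenburg and Schlein [COS]. They obtain the error $Ce^{ce^{c|t|}}N^{-1/8}$ for $V\in L^3$ and for data with prepared short-range correlations. They leave open whether any explicit rate holds for uncorrelated ("flat") data.

### 1.3 New results

Write $\gamma^{(k)}_\psi$ for the $k$-particle reduced density of $\psi$, normalized to have trace one.

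**Theorem 1.** *Let $\psi_N$ be normalized bosonic $N$-particle states with $\mathfrak q(\psi_N)\le C_0N$. Suppose that $\gamma^{(1)}_{\psi_N}\to|\varphi_0\rangle\langle\varphi_0|$ in trace norm, with $\varphi_0\in H^1$. Then for every $k$,*
$$\lim_{N\to\infty}\ \sup_{t\in\mathbb R}\ \operatorname{Tr}\Big|\gamma^{(k)}_{e^{-itH}\psi_N}-|\varphi_t\rangle\langle\varphi_t|^{\otimes k}\Big|=0 .$$

By [LS], the hypotheses hold for the ground state of a trapped hard-sphere gas. Solutions of (1.1) scatter: $e^{-it\Delta}\varphi_t\to\varphi_+$ in $H^1$ as $t\to\infty$ [GV]. So the momentum distribution of the released gas converges to $|\widehat\varphi_+|^2$ as $N,t\to\infty$ in any order.

For the norm approximation, let $W(g)=e^{a^*(g)-a(g)}$ and let $\Omega$ be the vacuum. We identify Hilbert–Schmidt operators with their kernels. For a symmetric kernel $\zeta\in L^2(\mathbb R^6)$ with $\|\zeta\|_{\rm op}<1$, define the unit vector
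$$\xi(\zeta)=\det(1-\zeta^*\zeta)^{1/4}\exp\Big(\tfrac12\int\zeta(x,y)a_x^*a_y^*\Big)\Omega .$$
Let $\zeta_t$ be the mild solution of the $N$-independent operator equation
$$i\partial_t\zeta=\mathsf h\zeta+\zeta\mathsf h+M+\zeta M^*\zeta,\qquad \zeta_0=0,\tag{1.2}$$
where $\mathsf h=-\Delta+16\pi\mathfrak a|\varphi_t|^2$ and $M$ is multiplication by $8\pi\mathfrak a\varphi_t^2$. Up to sign conventions, this is the equation for $\mathrm{sh}(k)\,\mathrm{ch}(k)^{-1}$ in the appendix of [GM1], with the potential replaced by $8\pi\mathfrak a\delta$.

**Theorem 2.** *Let $\varphi_0$ be a normalized Schwartz function, and let $\gamma=10^{-4}$. There are real phases $\theta_N(t)$ and a constant $C=C(V,\varphi_0)$ such that, with $\Xi_t=e^{i\theta_N(t)}W(\sqrt N\varphi_t)\xi(\zeta_t)$,*
$$\sup_{t\in\mathbb R}\big\|e^{-itH}W(\sqrt N\varphi_0)\Omega-\Xi_t\big\|\le CN^{-\gamma}.$$
*Moreover, with $c_N=(e^{-N}N^N/N!)^{1/2}$, the $N$-particle component of $\Xi_t$ satisfies*
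$$\sup_{t\in\mathbb R}\big\|e^{-itH}\varphi_0^{\otimes N}-c_N^{-1}\Xi_t^{(N)}\big\|\le CN^{-\gamma}.$$

**Corollary 3.** *For such $\varphi_0$ there are $N$-independent unitaries $\mathcal U(t)$ such that, for every $\eta\in\mathcal F$,*
$$\lim_{N\to\infty}\sup_{t\in\mathbb R}\big\|e^{-itH}W(\sqrt N\varphi_0)\eta-e^{i\theta_N(t)}W(\sqrt N\varphi_t)\,\mathcal U(t)\eta\big\|=0 .$$
*They are determined by $\mathcal U(t)W(h)\Omega=W(h(t))\xi(\zeta_t)$, where $i\partial_th(t)=\mathsf h\,h(t)+M\overline{h(t)}$ and $h(0)=h$.*

The new points are hard cores, uniformity in time, and a rate for flat data. The last two are new at $\beta=1$ even for smooth $V$. Theorem 1 gives no rate. The exponent in Theorem 2 is not optimized and is much smaller than the fixed-time exponent of [COS].

### 1.4 Method

A state with spectral support in $\{H\le EN\}$ is bounded pointwise by a free heat evolution over time $1/(EN)$. This gives essentially optimal bounds on its pair and triple correlations, independently of $V$ (Lemma 5). These bounds replace the higher-derivative estimates of [ESY1, ESY2].

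For Theorem 1 we combine them with the compactness scheme of [ESY1] and with test functions dressed by Jastrow factors. Such dressing is related to [P] and to the oscillating test functions of [CM].

For Theorem 2 we multiply a Gaussian state by a centered Jastrow factor with a three-body correction. Products of Jastrow factors and Bogoliubov states were used for hard-sphere energy bounds in [BCOPS].

We write $A\lesssim B$ for $A\le CB$ with $C$ independent of $N$, $t$ and the length $\ell$ below. We always take $N$ large. By complex conjugation it suffices to treat $t\ge0$.

## 2. Two tools

### 2.1 Jastrow factors

Let $f$ minimize $\int 2|\nabla f|^2+V_Nf^2$ subject to $f\to1$ at infinity. We use the following facts from [LSSY, Appendix C]. The minimum is $8\pi\mathfrak a/N$. The minimizer is radial and subharmonic, satisfies $0\le f\le1$, and equals $1-\mathfrak a/(N|x|)$ beyond the range of $V_N$.

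Since $rf(r)$ is convex, it follows that
$$1-f\le \frac{\mathfrak a}{Nr},\qquad 0\le f'\le\min\Big(\frac1r,\frac{\mathfrak a}{Nr^2}\Big).$$

Fix a smooth function $0\le\chi\le1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $C/N\le\ell\le1$, with $C$ large, put
$$f_\ell=f^{\chi(|x|/\ell)},\qquad U_\ell=-2\frac{\Delta f_\ell}{f_\ell}\mathbf 1_{|x|\ge\ell},\qquad y_\ell=\frac{\mathfrak a\chi(|x|/\ell)}{|x|},\qquad w_\ell=2\Delta y_\ell+8\pi\mathfrak a\delta .$$
Then $w_\ell=\ell^{-3}w_1(\cdot/\ell)$ is smooth, with integral $8\pi\mathfrak a$. Both $U_\ell$ and $w_\ell$ are supported in $\ell\le|x|\le2\ell$, and
$$0\le 1-f_\ell\lesssim\frac{\mathbf 1_{|x|\le2\ell}}{N|x|},\qquad|\nabla f_\ell|\lesssim\frac{\mathbf 1_{|x|\le2\ell}}{|x|(1+N|x|)},\qquad|NU_\ell-w_\ell|\lesssim\frac1{N\ell^4}.\tag{2.1}$$
The Euler–Lagrange equation gives $(-2\Delta+V_N)f_\ell=U_\ell f_\ell$, tested against $H^1$ functions of finite potential energy.

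For a pair $e=\{i,j\}$ and an even function $v$, write $v_e=v(x_i-x_j)$. Let $\mathcal E$ be a set of pairs and $F=\prod_{e\in\mathcal E}f_{\ell,e}$. Let $F_e$ and $F_{ee'}$ be this product with the indicated factors omitted. Let $\mathfrak q'$ be the form $\mathfrak q$ without the potentials indexed by $\mathcal E$. Below, $\nabla$ is the gradient in all variables, and no symmetry is required.

**Lemma 4.** *If $\mathfrak q(\Psi)<\infty$ and $\mathfrak q'(A)<\infty$, then $\mathfrak q(FA)<\infty$ and*
$$\mathfrak q(\Psi,FA)=\mathfrak q'(F\Psi,A)+\Big\langle\Psi,\ F\sum_{e\in\mathcal E}U_{\ell,e}A-2\nabla F\cdot\nabla A-\sum_{e\ne e'}F_{ee'}\nabla f_{\ell,e}\cdot\nabla f_{\ell,e'}A\Big\rangle .$$

*Proof.* By (2.1) and Hardy's inequality, multiplication by $f_{\ell,e}$ is bounded on $H^1$. For $B\in C_c^\infty$, the scattering equation in the relative coordinate gives
$$\int\nabla f_{\ell,e}\cdot\nabla(\overline\Psi B)+(V_N-U_\ell)_ef_{\ell,e}\overline\Psi B=0.\tag{2.2}$$
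This needs only $\Psi\in H^1$ and $V_{N,e}^{1/2}\Psi\in L^2$. Taking $\Psi=f_{\ell,e}B$ shows that $\|V_{N,e}^{1/2}f_{\ell,e}B\|\le C_{N,\ell}\|B\|_{H^1}$. Hence $\mathfrak q(FA)<\infty$, and (2.2) extends to all $B\in H^1$. Now
$$\mathfrak q(\Psi,FA)-\mathfrak q'(F\Psi,A)=\int\nabla F\cdot\nabla(\overline\Psi A)+\sum_{e\in\mathcal E}V_{N,e}F\overline\Psi A-2\overline\Psi\,\nabla F\cdot\nabla A .$$
Insert $\nabla F=\sum_eF_e\nabla f_{\ell,e}$ and use (2.2) with $B=F_eA$. ∎

### 2.2 Correlation bounds

Let $P_E=\mathbf 1(H\le EN)\mathbf 1(\mathcal N\le2N)$, where $E\ge1$. For a function $K$ of $k$ points, let $\Sigma_k(K)$ be multiplication by $\sum K(x_{i_1},\dots,x_{i_k})$, summed over distinct indices.

**Lemma 5.** *For normalized $\Psi\in\operatorname{Ran}P_E$ and $v\ge0$,*
$$\langle\Psi,\Sigma_2(v(x-y))\Psi\rangle\lesssim E^2N^2\|v\|_1,\tag{2.3}$$
$$\langle\Psi,\Sigma_3(|x-y|^{-2}|x-z|^{-2})\Psi\rangle\lesssim E^2N^3,\tag{2.4}$$
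$$\langle\Psi,\Sigma_3(v(x-y,x-z))\Psi\rangle\lesssim E^3N^3\log^2(EN)\,\|v\|_1 .\tag{2.5}$$

*Proof.* Work in a sector with $n\le2N$ particles, and put $s=1/(EN)$. We have $|e^{-sH}\psi|\le e^{s\Delta}|\psi|$. For bounded $V\ge0$ this follows from Trotter's formula, and in general from monotone convergence of forms [S]. Therefore
$$|\Psi|\le\widetilde\Psi:=e^{s\Delta}|e^{sH}\Psi|,\qquad\|e^{sH}\Psi\|\le e .$$
It suffices to prove the bounds for $\widetilde\Psi$. This function is symmetric, and $\langle\widetilde\Psi,(n-\Delta)^j\widetilde\Psi\rangle\le C_j(EN)^j$. Define the Fourier multipliers
$$m_2=\langle p_1\rangle^2\langle p_2\rangle^2,\qquad m_3=\langle p_1\rangle^2\langle p_2\rangle^2\langle p_3\rangle^2\big(1+s(p_1^2+p_2^2+p_3^2)\big).$$
By symmetry, $\frac{n!}{(n-k)!}\langle\widetilde\Psi,m_k\widetilde\Psi\rangle\lesssim(EN)^k$ for $k=2,3$. Hardy's inequality in $y$ and in $z$ now gives (2.4).

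Next fix the differences between $x_1,\dots,x_k$ and integrate $|\widetilde\Psi|^2$ over all remaining variables. By Plancherel and Cauchy–Schwarz, the result is at most
$$C\langle\widetilde\Psi,m_k\widetilde\Psi\rangle\,\sup_P\int_{p_1+\dots+p_k=P}m_k^{-1}.$$
For $k=2$ the supremum is at most $\int\langle p\rangle^{-4}dp$. For $k=3$, the arithmetic–geometric mean inequality gives
$$m_3^{-1}\le\sum_{i<j}\mu(p_i)\mu(p_j),\qquad\mu(p)=\langle p\rangle^{-3}(1+sp^2)^{-1/2},$$
and $\int\mu\lesssim\log(1/s)$. This proves (2.3) and (2.5). ∎

## 3. Proof of Theorem 1

### 3.1 Dressed test functions

Fix $k\ge1$ and $1\le E\le E'$. Constants in this section may depend on these numbers. We keep $\ell$ fixed as $N\to\infty$, so we may assume $N\ge\ell^{-2}$.

Call the particles $\mathbf x=(x_1,\dots,x_k)$ *tagged*. Let $\mathcal E$ consist of the at most $kN$ pairs in $\{1,\dots,N\}$ that contain a tagged particle. For $h\in\mathcal S(\mathbb R^{3k})$ and a symmetric function $\eta$ of the other $N-k$ particles, define
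$$D_h\eta=F\,h\otimes\eta,\qquad D^0_h\eta=h\otimes\eta,\qquad[h]=\max_{j\le k}\sup_{\mathbf x}\,(|h|+|\nabla h|)\prod_{i\le k,\,i\ne j}\langle x_i\rangle^2 .$$

Let $e\in\mathcal E$ and $v\ge0$. Integrating first over a tagged variable of $e$ gives
$$\int v_e\,(|h|^2+|\nabla h|^2)\,d\mathbf x\lesssim[h]^2\|v\|_1 .\tag{3.1}$$
For distinct $e,e'\in\mathcal E$, $v,v'\ge0$ and $\eta\in\operatorname{Ran}P_{E'}$ we also have
$$\int v_ev'_{e'}|h\otimes\eta|^2\lesssim[h]^2\|v\|_1\|v'\|_1\|\eta\|^2 .\tag{3.2}$$
Indeed, if one pair has a tagged index that is not in the other, integrate over that variable first. Otherwise $e=\{i,j\}$ and $e'=\{i,m\}$ with $j,m>k$. Then integration over $\mathbf x$ produces $(v*v')(x_j-x_m)$, and (2.3) applies to $\eta$.

Since $(1-F)^2\le\sum_e(1-f_{\ell,e})$, (2.1) and (3.1) give
$$\|D_h-D_h^0\|\lesssim\ell\,[h].\tag{3.3}$$
Put $\mathcal W_\ell=\sum_{i\le k}w_\ell(x_i-x_{k+1})$. Let $\Psi\in\operatorname{Ran}P_E$ be a normalized $N$-particle state. By Cauchy–Schwarz, (2.3) and (3.1),
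$$|\langle\Psi,\mathcal W_\ell\,h\otimes\eta\rangle|\lesssim[h]\,\|\eta\|\qquad\text{for every }\eta\in L^2 .\tag{3.4}$$

**Lemma 6.** *For such $\Psi$ and for $\eta\in\operatorname{Ran}P_{E'}$,*
$$\langle H\Psi,D_h\eta\rangle-\langle\Psi,D_hH\eta\rangle-\langle\Psi,D_{-\Delta h}\eta\rangle=\langle\Psi,\mathcal W_\ell\,h\otimes\eta\rangle+O(\ell^{1/2}[h]\,\|\eta\|).$$

*Proof.* Normalize $[h]=\|\eta\|=1$. The left side is the last inner product in Lemma 4, with $A=h\otimes\eta$. Put $b=N|\nabla f_\ell|$. Then $b\lesssim|x|^{-2}$ and $\|b\|_1\lesssim\ell$.

The term $\nabla F\cdot\nabla A$ is a sum over $O(N)$ pairs $e=\{i,j\}$. We have $\|\nabla_j\eta\|\lesssim1$ for $j>k$. So by (2.3) and (3.1), each pair contributes at most
$$\frac CN\Big(\int b_e|\Psi|^2\Big)^{1/2}\Big(\int b_e(|\nabla_iA|^2+|\nabla_jA|^2)\Big)^{1/2}\lesssim\frac\ell N .$$

In the double sum only overlapping pairs contribute, and there are $O(N^2)$ of them. By (2.4) and (3.2), each contributes at most
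$$\frac1{N^2}\Big(\int b_eb_{e'}|\Psi|^2\Big)^{1/2}\Big(\int b_eb_{e'}|A|^2\Big)^{1/2}\lesssim\frac{\ell}{N^2}.$$

In the potential term, (3.1) and (3.2) give
$$\int|NU_{\ell,e}|(1-F)^2|A|^2\lesssim\ell^2+(N\ell)^{-1}\lesssim\ell .$$
So by Cauchy–Schwarz and (2.3), replacing $F$ by $1$ costs $O(\ell^{1/2})$. As in (3.4), dropping the pairs of two tagged particles costs $O(1/N)$, and replacing $(N-k)U_\ell$ by $w_\ell$ costs $O(1/(N\ell))$. Symmetry in the untagged variables finishes the proof. ∎

The next lemma says that removing $k$ particles does not raise the energy scale.

**Lemma 7.** *We have $\|(1-P_{2E})(D_h^0)^*P_E\|\to0$ as $N\to\infty$, uniformly for bounded $[h]+\|h\|_{H^2}$.*

*Proof.* Take $E'>2E$ and let $X=P_ED_h(P_{E'}-P_{2E})$, where $P_E$ includes the projection onto symmetric functions. Lemma 6 and (3.4) give $\|HX-XH\|\le C$. Multiplying by $H^{-1}$ on the right, we get
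$$\|X\|\le\tfrac12\|X\|+\frac C{2EN}.$$
Hence $\|X\|\to0$.

Since $V\ge0$, we have $\mathfrak q((D_h^0)^*\Psi)\le\|h\|_2^2\,\mathfrak q(\Psi)$. Thus $\|(1-P_{E'})(D^0_h)^*P_E\|\le\|h\|_2(E/E')^{1/2}$. Combine these two bounds with (3.3). Let $N\to\infty$, then $\ell\to0$, then $E'\to\infty$. ∎

### 3.2 The limiting hierarchy

Let $\Psi_N\in\operatorname{Ran}P_E$ be normalized $N$-particle states. Put $\Psi_t=e^{-itH}\Psi_N$, with reduced densities $\gamma^{(k)}_{N,t}$. Fix $h$ and define
$$h_t=e^{it\Delta}h,\qquad\eta_t=P_{2E}D_{h_t}^*\Psi_t,\qquad\eta_t^0=(D^0_{h_t})^*\Psi_t,\qquad m_N(t)=\|\eta^0_t\|^2=\langle h_t,\gamma_{N,t}^{(k)}h_t\rangle .$$
By (3.3) and Lemma 7,
$$\|\eta_t-\eta_t^0\|\le C\ell+o(1),\tag{3.5}$$
locally uniformly in $t$. When $k=1$, the dispersive estimate gives $[h_t]\lesssim\langle t\rangle^{-3/2}$, so (3.5) holds uniformly in $t$.

The number $\langle\Psi_t,D_{h_t}H\eta_t\rangle=\langle\eta_t,H\eta_t\rangle$ is real. So Lemma 6, with $E'=2E$, gives
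$$\frac d{dt}\|\eta_t\|^2=-2\operatorname{Im}\langle\Psi_t,\mathcal W_\ell\,h_t\otimes\eta_t\rangle+O(\ell^{1/2}[h_t]).\tag{3.6}$$
Since $\ell$ is arbitrary, (3.4)–(3.6) imply
$$|m_N(t)-m_N(s)|\le C\int_s^t[h_r]\,dr+o(1),\qquad s\le t.\tag{3.7}$$
This holds locally uniformly in $s,t$, and uniformly when $k=1$.

Apply the Arzelà–Ascoli argument to a countable dense set of functions $h$. Every subsequence has a further subsequence along which $\gamma_{N,t}^{(k)}\to\gamma_t^{(k)}$ weak-$*$ in the trace class, for all $k$ and locally uniformly in $t$.

*A priori bound.* Let $0\le B\le1-\Delta$ be a finite-rank one-particle operator. By Lemma 7 and symmetry,
$$\langle\eta_t^0,B_{k+1}\eta_t^0\rangle\le(1+2E)\|\eta_t^0\|^2+o(1).$$
In the limit, and by density,
$$\operatorname{Tr}\big[(|g\rangle\langle g|\otimes B)\gamma_t^{(k+1)}\big]\le(1+2E)\langle g,\gamma^{(k)}_tg\rangle\qquad\text{for all }g\in L^2(\mathbb R^{3k}).$$
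Also $\operatorname{Tr}B\gamma_t^{(1)}\le1+E$. By induction, $\operatorname{Tr}B^{\otimes k}\gamma_t^{(k)}\le(1+2E)^k$. Letting $B$ increase to $1-\Delta$ gives
$$\operatorname{Tr}\,(1-\Delta)^{\otimes k}\gamma_t^{(k)}\le(1+2E)^k .\tag{3.8}$$
The weak quantum de Finetti theorem (see [CHPS, Theorem 2.2]) gives $\gamma_t^{(k)}=\int|\phi\rangle\langle\phi|^{\otimes k}d\mu_t(\phi)$, where $\mu_t$ is a phase-invariant probability measure on the unit ball of $L^2$. By (3.8), $\|\phi\|_{H^1}^2\le1+2E$ almost surely.

*The equation.* Integrate (3.6) and use (3.4) and (3.5) to replace $\eta$ by $\eta^0$. The integrand becomes
$$-2\operatorname{Im}\operatorname{Tr}\big[\gamma^{(k+1)}_{N,r}\,\mathcal W_\ell\,(|h_r\rangle\langle h_r|\otimes1)\big].$$
Inserting $\mathbf 1(|p_{k+1}|\le\Lambda)$ on the right makes the test operator Hilbert–Schmidt. By the energy bound, this changes the trace by $O(1/\Lambda)$. We can therefore let $N\to\infty$.

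We then let $\ell\to0$, using that $w_\ell*|\phi|^2\to8\pi\mathfrak a|\phi|^2$ in $L^2$, uniformly on bounded subsets of $H^1$. As $h$ is arbitrary, we obtain
$$\gamma_t^{(k)}=e^{it\Delta}\gamma_0^{(k)}e^{-it\Delta}-8\pi i\mathfrak a\sum_{j\le k}\int_0^te^{i(t-r)\Delta}\operatorname{Tr}_{k+1}\big[\delta(x_j-x_{k+1}),\gamma_r^{(k+1)}\big]e^{-i(t-r)\Delta}dr .$$

We now use the uniqueness theorem [CHPS, Theorem 2.3]. It states that a solution of this hierarchy that satisfies (3.8), and is at each time a weak-$*$ limit of bosonic reduced densities, is given by
$$\gamma_t^{(k)}=\int|\mathsf S_t\phi\rangle\langle\mathsf S_t\phi|^{\otimes k}d\mu_0(\phi),\tag{3.9}$$
where $\mathsf S_t$ is the flow of (1.1).

### 3.3 Conclusion

Take $E$ large and $\Psi_N=P_E\psi_N/\|P_E\psi_N\|$. Then $\|\Psi_N-\psi_N\|\le\kappa:=(2C_0/E)^{1/2}$. Every limit point therefore satisfies
$$\int|\langle\varphi_0,\phi\rangle|^{2k}d\mu_0(\phi)\ge1-2\kappa\qquad\text{for all }k.$$
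Letting $k\to\infty$ shows that $\mu_0$ gives mass at least $1-2\kappa$ to the circle $\{e^{i\theta}\varphi_0\}$. By (3.9), for every $T$,
$$\liminf_N\inf_{0\le t\le T}\langle\varphi_t,\gamma^{(1)}_{N,t}\varphi_t\rangle\ge1-2\kappa .$$

By scattering [GV], we can choose a normalized $h\in\mathcal S(\mathbb R^3)$ and a time $T$ such that $\|\varphi_t-h_t\|_2\le\kappa$ for $t\ge T$. Increase $T$ until $C\int_T^\infty[h_r]\,dr\le\kappa$ in (3.7). It follows that
$$\liminf_N\inf_{t\ge0}\langle\varphi_t,\gamma^{(1)}_{N,t}\varphi_t\rangle\ge1-7\kappa .$$
Replacing $\Psi_N$ by $\psi_N$ costs another $2\kappa$. Now let $E\to\infty$ and use the standard inequality
$$\operatorname{Tr}\big|\gamma^{(k)}-|\varphi\rangle\langle\varphi|^{\otimes k}\big|\le\big(8k(1-\langle\varphi,\gamma^{(1)}\varphi\rangle)\big)^{1/2}.\qquad∎$$

## 4. Estimates for the effective dynamics

In Sections 4 and 5 we use only that $\frac12\le\|\varphi_0\|_2^2\le\frac32$ and that $\varphi_0$ lies in a bounded subset of $\mathcal S$. Put
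$$\ell=N^{-1/5000},\qquad t_\ell=\ell^{-4},\qquad\rho=|\varphi_t|^2,\qquad\tau=\langle t\rangle^{-3/2},\qquad\omega(x)=\tau\,\big\langle x/\langle t\rangle\big\rangle^{-2}.$$
Then $\|\omega\|_2\lesssim1$ and $\|\omega\|_\infty\le\tau$. Also $\omega(x)\lesssim\omega(y)$ when $|x-y|\le1$.

### 4.1 The condensate

Let $\|\psi\|_{\mathcal S^m}=\|(1-\Delta+x^2)^{m/2}\psi\|_2$ and $J=e^{it\Delta}xe^{-it\Delta}=x+2it\nabla$. We have $\|e^{it\Delta}\psi\|_\infty\lesssim\tau\|\psi\|_{\mathcal S^2}$. Writing $x=J-2it\nabla$ then gives
$$|\partial^\alpha e^{it\Delta}\psi(x)|\lesssim\omega(x)\|\psi\|_{\mathcal S^{4+|\alpha|}}.\tag{4.1}$$
This also holds for Hilbert-space-valued $\psi$.

The interaction Morawetz inequality [CKSTT] and the Strichartz estimates give the standard bound $\|\varphi\|_{L^2_tW^{1,6}_x}\le C(\|\varphi_0\|_{H^1})$; compare [GM1, Section 3]. In particular $\int\|\varphi_t\|_\infty^2dt\lesssim1$.

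Moser's inequality gives $\|\nabla^m(|\varphi|^2\varphi)\|_2\lesssim\|\varphi\|_\infty^2\|\nabla^m\varphi\|_2$. The same holds with $J$ in place of $\nabla$, since $J=e^{ix^2/4t}\,2it\nabla\,e^{-ix^2/4t}$. By Gronwall's lemma, $e^{-it\Delta}\varphi_t$ is bounded in every $\mathcal S^m$. Use (4.1) and the identity $2it\nabla(\bar\phi\psi)=\bar\phi J\psi-\psi\overline{J\phi}$ to conclude that
$$|\partial^\alpha\varphi_t|+|\partial^\alpha\dot\varphi_t|\lesssim\omega,\qquad\|(t\nabla)^\alpha\partial^{\alpha'}\rho\|_\infty\lesssim\tau^2.\tag{4.2}$$

### 4.2 The pair kernel

Let $\zeta^\ell$ solve (1.2) with $M$ replaced by the operator with kernel
$$M^\ell_t(x,y)=\mathbf 1_{t\le t_\ell}\,w_\ell(x-y)\varphi_t(x)\varphi_t(y).$$

**Lemma 8.** *Both $\zeta$ and $\zeta^\ell$ exist globally and are symmetric. For some $c,C>0$ they remain in the set*
$$\mathcal Z=\{\|\cdot\|_{\rm op}\le1-c,\ \|\cdot\|_2\le C\}.$$
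*The kernel $\zeta_t^\ell$ is a Schwartz function, and for $|\alpha|\le2$,*
$$\|\zeta^\ell_t\|_{H^1}\lesssim\ell^{-1/2},\qquad\|\zeta^\ell_t-\zeta_t\|_2\lesssim\ell^{1/2},\tag{4.3}$$
$$|\partial^\alpha\zeta_t^\ell(x,y)|\lesssim\ell^{-52}\omega(x)\omega(y),\qquad\|\partial_x^\alpha\zeta^\ell_t(x,\cdot)\|_2\lesssim\ell^{-52}\omega(x).\tag{4.4}$$

*Proof. Operator norm.* Both $M$ and $M^\ell$ have operator norm $O(\tau^2)$. The linear system
$$i\dot A=\mathsf hA+MB,\qquad i\dot B=-\mathsf hB-M^*A,\qquad A_0=0,\quad B_0=1,$$
has a bounded global mild solution, and $B^*B-A^*A=1$ is conserved. Since $B^*B\ge1$, norm continuity in the interaction picture shows that $B$ stays invertible. Then $\zeta=AB^{-1}$ solves (1.2), and $1-\zeta^*\zeta=(BB^*)^{-1}$ is bounded below. Uniqueness follows from Gronwall's lemma, and it implies symmetry. The same argument applies to $\zeta^\ell$.

*The source term.* Let
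$$\sigma_t^\ell=-i\int_0^te^{i(t-s)(\Delta_x+\Delta_y)}M_s^\ell\,ds,$$
and define $\sigma_t$ likewise with $M$. Use the variables $X=(x+y)/2$ and $r=x-y$, with dual variables $P$ and $p$. The Fourier transform of $M^\ell_t$ in $r$ is
$$\int e^{-ip\cdot r}w_\ell(r)\varphi_t(X+\tfrac r2)\varphi_t(X-\tfrac r2)\,dr\qquad(t\le t_\ell),$$
while that of $M_t$ is $8\pi\mathfrak a\varphi_t(X)^2$. By (4.2), their $H^1_X$ norms are $O(\tau\langle\ell p\rangle^{-1})$ and $O(\tau)$. The norm of their difference is $O(\tau\min(1,\ell\langle p\rangle))$. The time derivatives obey the same bounds.

For $|p|\ge1$, integrate by parts in time against $e^{is(P^2/2+2p^2)}$, as in [GM1, Section 4]. This gains a factor $\langle p\rangle^{-2}$. Since $\tau$ is integrable, we get $\|\sigma_t\|_2+\|\sigma^\ell_t\|_2\lesssim1$ and
$$\|\sigma_t^\ell\|_{H^1}^2\lesssim\int\frac{dp}{\langle p\rangle^2\langle\ell p\rangle^2}\lesssim\frac1\ell,\qquad\|\sigma^\ell_t-\sigma_t\|_2^2\lesssim\int\frac{\min(1,\ell\langle p\rangle)^2}{\langle p\rangle^4}dp+\frac1{t_\ell}\lesssim\ell .$$

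*The remaining terms.* Apart from the Laplacians and the source, the right side of (1.2) is
$$16\pi\mathfrak a\rho\,\zeta+\zeta C_t,\qquad C_t=16\pi\mathfrak a\rho+M^*\zeta,\qquad\|C_t\|_{\rm op}\lesssim\tau^2.$$
Regard $C_t$ as given, so that the equation is linear. Its Dyson series converges in $L^2$. For $\zeta^\ell$ it also converges in $H^1_xL^2_y$. With symmetry, this gives the $L^2$ and $H^1$ bounds.

For $t\le t_\ell$ we have $\|(M^\ell-M)^*\|_{H^1\to L^2}\lesssim\ell\tau^2$. Therefore
$$\|\zeta(M^\ell-M)^*\zeta^\ell\|_2\lesssim\tau^2(\ell^{1/2}+\mathbf 1_{t>t_\ell}).$$
Gronwall's lemma for $\zeta^\ell-\zeta$ completes the proof of (4.3).

*Pointwise bounds.* By (4.2), the Dyson series for $\zeta^\ell$ also converges in each norm $\sum_{|\alpha|+|\alpha'|\le m}\|J_x^\alpha\partial_x^{\alpha'}\cdot\|_2$. Applied to $M^\ell_t$, each $J_x$ or $\partial_x$ costs at most $C\langle t\rangle/\ell\lesssim\ell^{-5}$. For $m=10$, the source thus has norm $O(\ell^{-52}\tau)$. By symmetry, $e^{-it(\Delta_x+\Delta_y)}\zeta_t^\ell$ is $O(\ell^{-52})$ in $\mathcal S^{10}(\mathbb R^6)$. Apply (4.1) in one or both variables to get (4.4). ∎

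### 4.3 Fock space estimates

Write $\|\eta\|_{(m)}=\|(\mathcal N+1)^m\eta\|$. Constants may depend on $m$. For Fock-space-valued functions $\eta(\mathbf x)$ we have the elementary bound
$$\Big\|\int a^*_{x_1}\cdots a^*_{x_j}\eta(\mathbf x)\,d\mathbf x\Big\|_{(m)}^2\lesssim\int\|\eta(\mathbf x)\|^2_{(m+j/2)}\,d\mathbf x.\tag{4.5}$$

Applying $\lambda^{\mathcal N}$ to $\exp(\frac12\int\zeta a^*a^*)\Omega$ replaces $\zeta$ by $\lambda^2\zeta$. Taking $\lambda$ slightly above $1$ shows that all norms $\|\xi(\zeta)\|_{(m)}$ are bounded on $\mathcal Z$. Differentiating along segments in this convex set shows that $\zeta\mapsto\xi(\zeta)$ is Lipschitz from $L^2$ to each of these norms.

From now on we write
$$W=W(\sqrt N\varphi_t),\qquad\xi=\xi(\zeta_t^\ell),\qquad G=W\xi,\qquad\tilde a_x=W^*a_xW=a_x+\sqrt N\varphi_t(x).$$
We have $a_x\xi=a^*(\zeta^\ell(x,\cdot))\xi$. For a one-particle operator $D$, it follows that $d\Gamma(D)\xi=\int(D\zeta^\ell)(x,y)a_x^*a_y^*\xi$. Hence
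$$\|d\Gamma(D)\xi\|_{(m)}\lesssim\ell^{-1/2}\|D\|_{H^1\to L^2}.\tag{4.6}$$

Also, $a_{x_1}\cdots a_{x_k}\xi$ is a sum of products of at most $k$ factors $\zeta^\ell(x_i,x_j)$ or $a^*(\zeta^\ell(x_i,\cdot))$, applied to $\xi$. Put $L=\ell^{-260}\le N^{1/10}$. For $k\le5$ and $|\alpha|\le2$, (4.4) gives
$$\|\partial^\alpha a_{x_1}\cdots a_{x_k}\xi\|_{(m)}\lesssim L\prod_i\omega(x_i),\qquad\|\partial^\alpha\tilde a_{x_1}\cdots\tilde a_{x_k}\xi\|_{(m)}\lesssim N^{k/2}\prod_i\omega(x_i).\tag{4.7}$$
By Bose symmetry, $(\nabla_x-\nabla_y)\tilde a_x\tilde a_y\xi$ vanishes at $x=y$. Therefore
$$\|(\nabla_x-\nabla_y)\tilde a_x\tilde a_y\xi\|_{(m)}\lesssim N|x-y|\,\omega(x)\omega(y)\qquad(|x-y|\le1).\tag{4.8}$$

To prove both parts of Theorem 2 at once, we use the norm
$$\|\Psi\|_*=\|\Psi\|+N^{1/4}\sup_n\|\Psi^{(n)}\|.$$
It is monotone in $|\Psi|$, and it is not increased by $e^{-itH}$ or $P_E$.

**Lemma 9.** $\|W\eta\|_*\lesssim\|\eta\|_{(1)}$.

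*Proof.* Let $\nu=N\|\varphi_t\|_2^2$, $\phi=\varphi_t/\|\varphi_t\|_2$ and $p_n=\|(W\eta)^{(n)}\|$. The identity $a(\phi)W\eta=\sqrt\nu\,W\eta+Wa(\phi)\eta$ gives
$$\sqrt\nu\,(p_n-p_{n+1})\le r_n:=|\sqrt{n+1}-\sqrt\nu|\,p_{n+1}+\|(Wa(\phi)\eta)^{(n)}\|.$$
Since
$$\|(\mathcal N-\nu)W\eta\|\lesssim\sqrt N\|\eta\|_{(1)},\tag{4.9}$$
we have $\sum r_n^2\lesssim\|\eta\|_{(1)}^2$. Thus $p_n^2=\sum_{j\ge n}(p_j-p_{j+1})(p_j+p_{j+1})\lesssim N^{-1/2}\|\eta\|^2_{(1)}$. ∎

For a symmetric kernel $K$, define the centered statistic
$$I_k(K)=\int K(\mathbf x):\prod_{i\le k}\big(a_{x_i}^*a_{x_i}-N\rho(x_i)\big):d\mathbf x,$$
where the colons denote normal ordering. This is a multiplication operator, and
$$\Sigma_k(K)=\sum_{j=0}^k\binom kjI_j\Big(N^{k-j}\!\int K\rho^{\otimes(k-j)}\Big).\tag{4.10}$$
In $W^*I_k(K)W$, each variable carries one of the factors $\sqrt N\varphi\,a^*$, $\sqrt N\bar\varphi\,a$ or $a^*a$.

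**Lemma 10.** *For $k\le3$,*
$$\|W^*I_k(K)G\|_{(m)}\lesssim N^{k/2}\|K\omega^{\otimes k}\|_2.\tag{4.11}$$
*The terms containing a factor $a^*a$ obey this bound with an additional factor $LN^{-1/2}$. Moreover, for $K=v(x-y)$ and any $\eta$,*
$$\|W^*I_2(v)W\eta\|_{(m)}\lesssim(N\|v\|_2+\|v\|_\infty)\|\eta\|_{(m+2)}.\tag{4.12}$$

*Proof.* A term without a factor $a^*a$ is bounded by the $L^2$ norm of its kernel times a moment of $\mathcal N$. For any other term, apply (4.5) to the creation operators and the first bound of (4.7) to the annihilation operators. Then use Cauchy–Schwarz and $\|\omega\|_2\lesssim1$ in the variables that carry $\bar\varphi\,a$. This proves the first two claims.

In (4.12), the terms with zero, one and two factors $a^*a$ are bounded by constant multiples of $N\|v\|_2$, $\sqrt N\|v\|_2$ and $\|v\|_\infty$, respectively. ∎

## 5. Proof of Theorem 2

### 5.1 The approximate solution

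Set
$$\epsilon=\tfrac1{100},\qquad\sigma=N^{-1/2-\epsilon},\qquad R=N^{-1/2+\epsilon},\qquad E=\ell^{-1}.$$

*Two-body correlations.* Write $f_\ell=f_\sigma e^{-u}$, where
$$u=\big(\chi(|x|/\sigma)-\chi(|x|/\ell)\big)\log f.$$
The function $u$ is smooth and supported in $\sigma\le|x|\le2\ell$. It satisfies
$$|\partial^\alpha u|\lesssim N^{-1}|x|^{-1-|\alpha|},\qquad\|Nu-y_\ell\|_1\lesssim\sigma^2+\ell/N\lesssim1/N.\tag{5.1}$$
Put $U'=4\nabla u\cdot\nabla f_\sigma/f_\sigma$. Direct differentiation gives
$$U_\sigma+U'+2\Delta u-2|\nabla u|^2=U_\ell .\tag{5.2}$$
Define
$$F=\prod_{i<j}f_\sigma(x_i-x_j),\qquad g=Nu*\rho,\qquad Q=\tfrac12I_2(u)=\tfrac12\Sigma_2(u)-\Sigma_1(g)+\tfrac N2\!\int g\rho .$$
Since $\nabla_iQ=\sum_{j\ne i}\nabla u(x_i-x_j)-\nabla g(x_i)$, we have
$$|\nabla Q|^2=\Sigma_2(|\nabla u|^2)+I_3(\Gamma)+I_2(K).\tag{5.3}$$
Here $\Gamma$ is the symmetrization of $\nabla u(x-y)\cdot\nabla u(x-z)$, and
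$$K(y,z)=N\int\rho(x)\,\nabla u(x-y)\cdot\nabla u(x-z)\,dx.$$

*Three-body correction.* The term $I_3(\Gamma)G$ is not small in $L^2$, so we cancel its short-distance part. Norms of translation-invariant three-body kernels are taken in the six relative coordinates.

Let $d^2=|x-y|^2+|y-z|^2+|z-x|^2$ and $\Gamma_1=\chi(d/R)\Gamma$. By (5.1),
$$\|\Gamma_1\|_\infty\lesssim N^{-2}\sigma^{-4}=N^{4\epsilon},\qquad\|\Gamma_1\|_1\lesssim R^2/N^2.$$
Suppose $|x-y|$ is the smallest of the three distances. Then
$$3\Gamma=\nabla u(x-y)\cdot\big(\nabla u(x-z)-\nabla u(y-z)\big)+\nabla u(z-x)\cdot\nabla u(z-y),$$
so $|\Gamma|\lesssim N^{-2}|x-y|^{-1}d^{-3}$. It follows that $\|\Gamma-\Gamma_1\|_2\lesssim N^{-2}R^{-1}$.

Let $\kappa$ be the uniform probability density on the ball of radius $R$ in $\mathbb R^9$. By Newton's theorem, $-\Delta\mathcal G=\delta-\kappa$ has a radial solution supported in that ball, with $\|\mathcal G\|_1\lesssim R^2$ and $\|\nabla\mathcal G\|_1\lesssim R$. Put
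$$s=\mathcal G*\Gamma_1,\qquad\Gamma'=-\Delta s=\Gamma_1-\kappa*\Gamma_1,\qquad S=\Sigma_3(s).$$
The kernels $s$ and $\Gamma'$ are smooth, symmetric and translation invariant. They vanish unless all three distances are at most $4R$. Using $\|\kappa*\Gamma_1\|_\infty\lesssim R^{-6}\|\Gamma_1\|_1$, we find
$$|s|\lesssim N^{-1+6\epsilon},\qquad|\nabla s|\lesssim N^{-1/2+5\epsilon},\qquad|\Gamma'|\lesssim N^{4\epsilon},\qquad\|\Gamma-\Gamma'\|_2\lesssim N^{-2}R^{-1}.\tag{5.4}$$

*The ansatz.* Fix a real $\Theta\in C_c^\infty(\mathbb R)$ with $\Theta(z)=e^z$ for $|z|\le1$. On the sectors $n\le2N$, define
$$\Phi_t=F\,\Theta(Z)\,G,\qquad Z=S-Q .$$
Set $\Phi_t=0$ on the other sectors.

The cutoff in $\Theta$ matters only on an exceptional set. Put
$$\mathcal M=\Sigma_2(\mathbf 1_{|x-y|\le4R}),\qquad\mathcal B=\{|Q|>\tfrac12\}\cup\{\mathcal M>N^{1/2+4\epsilon}\}.$$
A graph with at most $\mathcal M$ edges has $O(\mathcal M^{3/2})$ triangles, and each vertex lies in at most $\mathcal M$ of them. Hence (5.4) gives
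$$|S|\lesssim N^{-1/4+12\epsilon},\qquad|\nabla_iS|\lesssim N^{9\epsilon},\qquad|Z|<1\qquad\text{outside }\mathcal B.\tag{5.5}$$

By (4.10) and (4.12),
$$\|W^*QW\eta\|_{(m)}\lesssim\ell^{1/2}\|\eta\|_{(m+2)},\qquad\|W^*\mathcal MW\eta\|_{(m)}\lesssim N^{1/2+3\epsilon}\|\eta\|_{(m+2)}.$$
Iterating these bounds and using Chebyshev's inequality gives, for every $j$,
$$\|\mathbf 1_{\mathcal B}W\eta\|\le C_j\,\ell^{j/2}\|\eta\|_{(2j)}.\tag{5.6}$$

### 5.2 The residual

Apply Lemma 4 with $\sigma$ in place of $\ell$, with all pairs, and with $A=\Theta(Z)G$. This gives $P_E(H-i\partial_t)\Phi=P_E\mathcal R$, where
$$\mathcal R=F\big(-\Delta-i\partial_t+\tfrac12\Sigma_2(U_\sigma)\big)A-2\nabla F\cdot\nabla A-\sum_{e\ne e'}F_{ee'}\nabla f_{\sigma,e}\cdot\nabla f_{\sigma,e'}A .$$
Abbreviate $\nabla f_{ij}=(\nabla f_\sigma)(x_i-x_j)$ and $\nabla u_{ij}=(\nabla u)(x_i-x_j)$. We have
$$(-\Delta-i\partial_t)A=\Theta\,(-\Delta-i\partial_t)G-\Theta'\big(2\nabla Z\cdot\nabla+\Delta Z+i\dot Z\big)G-\Theta''|\nabla Z|^2G,$$
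$$\nabla F\cdot\nabla A=\sum_{i<j}F_{\{i,j\}}\nabla f_{ij}\cdot(\nabla_i-\nabla_j)A,$$
$$(\nabla_i-\nabla_j)Q=2\nabla u_{ij}+\sum_{k\ne i,j}(\nabla u_{ik}-\nabla u_{jk})-\nabla g(x_i)+\nabla g(x_j).$$
The term $2\nabla u_{ij}$ contributes $\frac12F\Theta'\Sigma_2(U')G$ to $\mathcal R$. Also $\|\nabla^2g\|_\infty\lesssim1$. We can therefore write
$$\mathcal R=F\Theta\,\mathcal R_1+\mathcal R_2+\mathcal R_3$$
with the following three pieces.

The *main term* is
$$\mathcal R_1=\Big(-\Delta-i\partial_t+2\nabla Q\cdot\nabla+\tfrac12\Sigma_2(U_\sigma+U')+\Delta Q+i\dot Q-|\nabla Q|^2-\Delta S\Big)G .$$

The *cutoff term* is
$$\begin{aligned}\mathcal R_3={}&F(\Theta'-\Theta)\big(2\nabla Q\cdot\nabla+\tfrac12\Sigma_2(U')+\Delta Q+i\dot Q-\Delta S\big)G\\&-F(\Theta''-\Theta)|\nabla Q|^2G-\mathbf 1_{\mathcal B}F\Theta''|\nabla S|^2G .\end{aligned}$$

The *contact term* $\mathcal R_2$ collects everything else. It satisfies $|\mathcal R_2|\lesssim T_1+T_2+T_3$, where, with sums over distinct indices,
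$$T_1=\sum_{i,j}|\nabla f_{ij}|\big(|(\nabla_i-\nabla_j)G|+|x_i-x_j||G|\big),$$
$$T_2=\sum_{i,j,k}|\nabla f_{ij}|\big(|\nabla f_{ik}|+|\nabla u_{ik}-\nabla u_{jk}|\big)|G|,$$
$$T_3=\sum_i|\nabla_iS|\,Y_i,\qquad Y_i=|\nabla_iG|+\Big(N^{9\epsilon}+\sum_{j\ne i}b(x_i-x_j)\Big)|G|.$$
Here $b=|\nabla f_\sigma|+|\nabla u|$.

### 5.3 The main term

**Lemma 11.** *There is a locally bounded function $\lambda(t)\in\mathbb C$ such that*
$$\|\mathcal R_1-\lambda G\|_*\lesssim\tau\big(\ell^{1/2}+\ell^{-3/2}\mathbf 1_{t>t_\ell}\big).$$

*Proof.* Write $\eta\equiv\eta'$ if $\eta-\eta'$ is a multiple of $\xi$ plus a vector that is $O(\ell^{1/2}\tau)$ in every norm $\|\cdot\|_{(m)}$. By (5.2) and (5.3), up to a multiple of $G$,
$$\begin{aligned}\mathcal R_1={}&\big(-\Delta-i\partial_t+2\nabla Q\cdot\nabla+\tfrac12I_2(U_\ell)+I_1(NU_\ell*\rho-\Delta g-i\dot g)\big)G\\&+\big(\Sigma_3(\Gamma')-I_3(\Gamma)-I_2(K)\big)G .\end{aligned}\tag{5.7}$$

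*Step 1: the second line of (5.7).* We use (4.11) throughout.

By (5.1), $|K(y,z)|\lesssim\tau^2N^{-1}|y-z|^{-1}\mathbf 1_{|y-z|\le4\ell}$. So $I_2(K)$ contributes $O(\ell^{1/2}\tau)$.

By (5.4), $I_3(\Gamma-\Gamma')$ contributes $O(N^{-1/2}R^{-1}\tau)=O(N^{-\epsilon}\tau)$.

By (4.10), $\Sigma_3(\Gamma')-I_3(\Gamma')$ is a constant plus an $I_2$ term and an $I_1$ term. The last two contribute at most
$$C\big(N^{2+4\epsilon}R^{9/2}+N^{5/2+4\epsilon}R^6\big)\tau\lesssim N^{-1/4+9\epsilon}\tau.$$
Thus $W^*$ applied to the second line is $\equiv0$.

*Step 2: the gradient term.* In second quantization,
$$\nabla Q\cdot\nabla=\int\nabla u(x-y)\cdot a_x^*\big(a_y^*a_y-N\rho(y)\big)\nabla a_x .$$
Put $\nu_y=W^*(a_y^*a_y-N\rho(y))W=a_y^*\tilde a_y+\sqrt N\bar\varphi(y)a_y$. Then
$$W^*\,2\nabla Q\cdot\nabla G=2\int\nabla u(x-y)\cdot\Big(N(\bar\varphi\nabla\varphi)(x)\,\nu_y+a_x^*\nu_y\nabla\tilde a_x+\sqrt N\bar\varphi(x)\,\nu_y\nabla a_x\Big)\xi .$$
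The continuity equation gives $2\operatorname{div}(\bar\varphi\nabla\varphi)=\Delta\rho-i\dot\rho$. So the first term equals $W^*I_1(-\Delta g+i\dot g)G$. The other two terms expand into pieces of four types.

(a) The piece containing $a_x^*a_y^*\tilde a_y\nabla\tilde a_x$. Since $\nabla u$ is odd, it equals
$$\int\nabla u(x-y)\cdot a_x^*a_y^*(\nabla_x-\nabla_y)\tilde a_x\tilde a_y\xi.$$
By (4.5) and (4.8), it is $O(N\||x|\nabla u\|_2\,\tau)=O(\ell^{1/2}\tau)$.

(b) The pieces containing $N\nabla\varphi(x)\bar\varphi(y)a_x^*a_y$ and $N\bar\varphi(x)\varphi(y)a_y^*\nabla a_x$. They have the form $d\Gamma(D)\xi$ with $\|D\|_{H^1\to L^2}\lesssim N\|\nabla u\|_1\tau^2\lesssim\ell\tau^2$. By (4.6), they are $O(\ell^{1/2}\tau)$.

(c) The pieces containing $\sqrt N\bar\varphi(y)a_x^*a_y\nabla a_x$ and $\sqrt N\bar\varphi(x)a_y^*a_y\nabla a_x$. By (4.5) and (4.7), they are $O(L\sqrt N\|\nabla u\|_1\tau^2)=O(\ell^{1/2}\tau)$.

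(d) The piece containing $N\bar\varphi(x)\bar\varphi(y)a_y\nabla a_x$. We have
$$a_y\nabla a_x\xi=\big(\nabla_x\zeta^\ell(x,y)+a^*(\nabla_x\zeta^\ell(x,\cdot))\,a^*(\zeta^\ell(y,\cdot))\big)\xi .$$
The first summand gives a multiple of $\xi$, of size $O(L\tau)$. The second gives $O(N\|\nabla u\|_1\tau^2\|\nabla\zeta^\ell\|_2\|\zeta^\ell\|_2)=O(\ell^{1/2}\tau)$.

We have shown that
$$W^*\,2\nabla Q\cdot\nabla G\equiv W^*I_1(-\Delta g+i\dot g)G,\qquad\|W^*\nabla Q\cdot\nabla G\|_{(m)}\lesssim N\tau .\tag{5.8}$$

*Step 3: the one-body terms.* The terms with $\dot g$ in (5.7) and (5.8) cancel. What remains is $I_1$ of the function
$$NU_\ell*\rho-2\Delta g=8\pi\mathfrak a\rho+(NU_\ell-w_\ell)*\rho+2(y_\ell-Nu)*\Delta\rho .$$
By (2.1) and (5.1), the last two summands are $O(\tau^2/(N\ell))$ in $L^\infty$. They are negligible by (4.11).

In $W^*(-\Delta-i\partial_t+I_1(8\pi\mathfrak a\rho))W$, the terms linear in $a$ and $a^*$ cancel by (1.1). Hence
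$$W^*\big(-\Delta-i\partial_t+I_1(8\pi\mathfrak a\rho)\big)G\equiv\big(d\Gamma(-\Delta+8\pi\mathfrak a\rho)-i\partial_t\big)\xi .$$

*Step 4: the pair term.* Consider $\frac12W^*I_2(U_\ell)G$. By Lemma 10, the terms with a factor $a_x^*a_x$ are $O(LN^{-1/2}\ell^{-3/2}\tau)$. In the other terms, replacing $NU_\ell$ by $w_\ell$ costs $O(N^{-1}\ell^{-5/2}\tau)$.

The operator with kernel $\varphi(x)w_\ell(x-y)\bar\varphi(y)$ differs from $8\pi\mathfrak a\rho$ by $O(\ell\tau^2)$ as a map $H^1\to L^2$. By (4.6),
$$\tfrac12W^*I_2(U_\ell)G\equiv d\Gamma(8\pi\mathfrak a\rho)\xi+\mathcal P\xi,\qquad\mathcal P=\tfrac12\int w_\ell(x-y)\varphi(x)\varphi(y)a_x^*a_y^*+\text{h.c.}$$

*Step 5.* Together, these steps give
$$W^*\mathcal R_1\equiv\big(d\Gamma(\mathsf h)+\mathcal P-i\partial_t\big)\xi.$$
Up to a multiple of $\xi$, the vector $(d\Gamma(\mathsf h)+\mathbf 1_{t\le t_\ell}\mathcal P-i\partial_t)\xi$ equals
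$$\tfrac12\int\big(\mathsf h\zeta^\ell+\zeta^\ell\mathsf h+M^\ell+\zeta^\ell M^{\ell*}\zeta^\ell-i\dot\zeta^\ell\big)(x,y)\,a_x^*a_y^*\xi=0 .$$
For $t>t_\ell$ we use $\|\mathcal P\xi\|_{(1)}\lesssim\ell^{-3/2}\tau$. Lemma 9 finishes the proof. ∎

### 5.4 The contact and cutoff terms

**Lemma 12.** $\|P_E\mathcal R_2\|_*+\|\mathcal R_3\|_*\lesssim\ell^{1/2}\tau$.

*Proof.* By (4.7), for $k\le5$ and $v\ge0$,
$$\langle G,\Sigma_k(v)G\rangle=\int v\,\|a_{x_1}\cdots a_{x_k}G\|^2\lesssim N^k\int v\prod_i\omega(x_i)^2.\tag{5.9}$$
The analogous bounds with derivatives on $G$ follow from (4.7) and (4.8). By Lemma 9, all of them also hold with $G$ replaced by $N^{1/4}G^{(n)}$. So the following argument bounds both parts of the norm $\|\cdot\|_*$.

Let $\Psi\in\operatorname{Ran}P_E$ be normalized. We estimate $\langle|\Psi|,T_j\rangle$ by Cauchy–Schwarz, using Lemma 5 for $\Psi$ and (5.9) for $G$.

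For $T_1$, put the weight $|x-y||\nabla f_\sigma(x-y)|$ on $\Psi$. Its integral is $O(\sigma^2/N)$. With (4.8), this gives
$$\langle|\Psi|,T_1\rangle\lesssim EN\sigma^2\tau=EN^{-2\epsilon}\tau.$$

The three-body kernel in $T_2$ has $L^1$ norm at most
$$\|\nabla f_\sigma\|_1^2+\||x|\nabla f_\sigma\|_1\|\nabla^2u\|_1\lesssim N^{-2}\sigma^2\log N.$$
Hence
$$\langle|\Psi|,T_2\rangle\lesssim E^{3/2}N^{-2\epsilon}(\log N)^2\,\tau.$$

For $T_3$, let $\mathbf 1_{ijk}$ indicate that the three mutual distances are at most $4R$. By (5.4),
$$T_3\lesssim N^{-1/2+5\epsilon}\sum_{i,j,k}\mathbf 1_{ijk}Y_i.$$
By (2.5), $\int\sum\mathbf 1_{ijk}|\Psi|^2\lesssim E^3N^{6\epsilon}\log^2N$. In $Y_i$, separate $b(x_i-x_j)$ and $b(x_i-x_k)$ from the rest of the sum. Since $\|b\|_1+\|b\|_2^2\lesssim1/N$, the three-, four- and five-point cases of (5.9) give
$$\int\sum\mathbf 1_{ijk}Y_i^2\lesssim N^3\big(N^{18\epsilon}R^6+R^3/N\big)\tau^2\lesssim N^{1/2+3\epsilon}\tau^2.$$
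Therefore
$$\langle|\Psi|,T_3\rangle\lesssim E^{3/2}N^{-1/4+10\epsilon}\tau.$$
All three bounds are $O(\ell^{1/2}\tau)$.

By (5.5), $\mathcal R_3$ is supported in $\mathcal B$, where $2|Q|+\mathcal M\ge1$. On the sectors $n\le2N$, all multiplication operators in $\mathcal R_3$ are bounded by a fixed power $N^{C_1}$. Thus
$$|\mathcal R_3|\lesssim N^{C_1}\mathbf 1_{\mathcal B}\big(|QG|+|\mathcal MG|+|\nabla Q\cdot\nabla G|\big).$$
By (4.10), (4.11) and (5.8), each of these three vectors has the form $W\eta$ with $\|\eta\|_{(m)}\le C_mN\tau$ for all $m$. Apply (5.6) with a large fixed $j$. This gives $\|\mathcal R_3\|\lesssim\tau/N$, and so $\|\mathcal R_3\|_*\lesssim N^{-3/4}\tau$. ∎

### 5.5 Conclusion

We first show that
$$\sup_t\|P_E\Phi_t-G_t\|_*\lesssim\ell^{1/2}.\tag{5.10}$$
This follows from four estimates.

1. By (4.9), $\|\mathbf 1_{\mathcal N>2N}G\|_*\lesssim N^{-1/4}$.
2. By (5.5), $|\Theta(Z)-1|\lesssim|Q|+N^{-1/4+12\epsilon}+\mathbf 1_{\mathcal B}$. So (4.11), (5.6) and Lemma 9 give $\|(\Theta(Z)-1)G\|_*\lesssim\ell^{1/2}$.
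3. By (5.9), $\|(1-F)G\|_*^2\lesssim N^2\|1-f_\sigma\|_1\lesssim N^{-2\epsilon}$.
4. By (5.9),
$$\mathfrak q(FG)\lesssim N+N^2\!\int(|\nabla f_\sigma|^2+V_Nf^2)+N^3\|\nabla f_\sigma\|_1^2\lesssim N.$$
The same holds for $N^{1/4}FG^{(n)}$. Hence $\|(1-P_E)\mathbf 1_{\mathcal N\le2N}FG\|_*\lesssim E^{-1/2}=\ell^{1/2}$.

Now put $y(t)=e^{itH}P_E\Phi_t$. By Lemmas 11 and 12,
$$\dot y=i\lambda y+r,\qquad\int_0^\infty\|r\|_*\,dt\lesssim\ell^{1/2}+\ell^{-3/2}t_\ell^{-1/2}\lesssim\ell^{1/2}.$$

The function $\lambda$ need not be real. However, $\|y\|=1+O(\ell^{1/2})$ by (5.10), and
$$\frac d{dt}\log\|y\|=-\operatorname{Im}\lambda+O(\|r\|).$$
So $|\int_s^t\operatorname{Im}\lambda|\lesssim\ell^{1/2}$ for all $s,t\ge0$. With $\theta_N(t)=-\int_0^t\operatorname{Re}\lambda$, Duhamel's formula gives
$$\|e^{i\theta_N(t)}y(t)-y(0)\|_*\lesssim\ell^{1/2}.$$

Apply $e^{-itH}$ and use (5.10) at times $0$ and $t$. By (4.3) and Lemma 9, replacing $\zeta^\ell$ by $\zeta$ costs $O(\ell^{1/2})$. We obtain
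$$\sup_t\big\|e^{-itH}W(\sqrt N\varphi_0)\Omega-\Xi_t\big\|_*\lesssim\ell^{1/2}=N^{-\gamma}.$$
The $N$-particle component of $W(\sqrt N\varphi_0)\Omega$ is $c_N\varphi_0^{\otimes N}$, and $c_N\sim(2\pi N)^{-1/4}$. Both statements of Theorem 2 follow. ∎

## 6. Proof of Corollary 3

Fix $h\in\mathcal S$. The proof above applies, with uniform constants, to the data $\varphi_0^N=\varphi_0+N^{-1/2}h$. Let $\varphi_t^N$ and $\zeta_t^N$ be the corresponding solutions, and put $d_t=\sqrt N(\varphi^N_t-\varphi_t)$.

By (4.2) and Gronwall's lemma, $\|d_t\|_{H^2}\lesssim1$. The difference $d_t-h(t)$ solves the linearized equation with a source that is $O(N^{-1/2}\tau)$ in $L^2$. So $\sup_t\|d_t-h(t)\|_2\lesssim N^{-1/2}$.

The function $(\varphi^N_t)^2-\varphi_t^2$ and its time derivative are $O(N^{-1/2}\tau)$ in $L^2$. The coefficients of (1.2) change by $O(N^{-1/2}\tau)$ in $L^\infty$. The proof of Lemma 8 therefore gives $\sup_t\|\zeta^N_t-\zeta_t\|_2\lesssim N^{-1/2}$.

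By the Weyl relations there are phases $\theta_N^h(t)$ such that, uniformly in $t$,
$$e^{-itH}W(\sqrt N\varphi_0)W(h)\Omega=e^{i\theta^h_N(t)}W(\sqrt N\varphi_t)W(h(t))\xi(\zeta_t)+o(1).$$
Take the inner product with the same identity for $h=0$.

The identities at $t=0$ show that the projection onto the closure of the form domain changes the initial vectors by $o(1)$. So the left side tends to $e^{-\|h\|^2/2}>0$. The right side is
$$e^{i(\theta_N^h-\theta_N)}\langle\xi(\zeta_t),W(h(t))\xi(\zeta_t)\rangle+o(1).$$
This expectation is positive, being the characteristic function of a centered Gaussian. Hence $e^{i(\theta^h_N-\theta_N)}\to1$ uniformly in $t$.

The contractions
$$e^{-i\theta_N(t)}W(\sqrt N\varphi_t)^*e^{-itH}W(\sqrt N\varphi_0)$$
thus converge, uniformly in $t$, on the total set $\{W(h)\Omega:h\in\mathcal S\}$. They therefore converge strongly on $\mathcal F$, uniformly in $t$. The limit $\mathcal U(t)$ preserves inner products. Its range is dense, because the linearized flow is invertible on $L^2$ and the Weyl operators act irreducibly. So $\mathcal U(t)$ is unitary. ∎
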